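# A power rate and a Weyl law with logarithmic remainder for the zeros of the semiclassical zeta function

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f^t$ be a $C^\infty$ contact Anosov flow on a closed manifold $M$ of dimension $2d+1$. Normalize the contact form $\alpha$ so that $f^t$ is its Reeb flow, and put $\operatorname{vol}M=\frac1{d!}\int_M|\alpha\wedge(d\alpha)^d|$. Let $\chi_0>0$ satisfy $\|Df^t|_{E_s}\|+\|Df^{-t}|_{E_u}\|\le Ce^{-\chi_0t}$ for $t\ge0$. The semiclassical (Gutzwiller–Voros) zeta function is
$$Z(s)=\exp\Big(-\sum_\gamma\sum_{m\ge1}\frac{e^{-sm|\gamma|}}{m\,|\det(1-D_\gamma^m)|^{1/2}}\Big),$$
where $\gamma$ runs over the prime periodic orbits and $D_\gamma$ is the linearized Poincaré map.

**Known results.** Faure and Tsujii [FT1, Theorem 1.2] proved that $Z$ is meromorphic on $\mathbb C$ and has the following properties.

* For each $\eta>0$, the half-plane $\operatorname{Re}s>-\chi_0+\eta$ contains finitely many poles, and all but finitely many of its zeros satisfy $|\operatorname{Re}s|<\eta$.
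* For each small $\delta>0$, the number of these zeros with $T\le\operatorname{Im}s\le T+T^\delta$ lies between $C^{-1}T^{d+\delta}$ and $CT^{d+\delta}$.

They later proved a leading-order Weyl law for isolated bands of Ruelle resonances with smooth potentials [FT3]. In [FT2, §3.2.1] they state that the leading constant is also obtained for the Hölder potential relevant to $Z$, so I do not claim that constant as new. Cekić and Guillarmou [CG] gave another proof of the first band in dimension 3, and Tsujii [T] gave a cohomological interpretation of the zeros. I know of no previous rate of approach to the imaginary axis, and no remainder estimate in the Weyl law, for general contact Anosov flows. This paper proves both.

**Theorem.** Suppose that $E_u$ and $E_s$ are $\beta$-Hölder, with $0<\beta\le1$. (This always holds for some $\beta$.) Fix $0<\eta<\chi_0$. Let $\mathcal Z$ be the zeros of $Z$ in $\operatorname{Re}s>-\chi_0+\eta$, counted with multiplicity, and let $N(T)=\#\{s\in\mathcal Z:0<\operatorname{Im}s\le T\}$.

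**(A)** Every $s\in\mathcal Z$ satisfies $|\operatorname{Re}s|\le C(1+|\operatorname{Im}s|)^{-\beta}$.

**(B)** As $T\to\infty$,
$$N(T)=\frac{\operatorname{vol}M}{(d+1)(2\pi)^{d+1}}\,T^{d+1}+O\Big(\frac{T^d}{\log T}\Big).$$

The theorem has three immediate consequences.

1. If $\dim M=3$, the bundles are $C^1$ [HK], so $|\operatorname{Re}s|=O(1/|\operatorname{Im}s|)$. The zeros then lie within a bounded number of mean spacings of the axis.
2. The local law $N(T+L)-N(T)\sim(2\pi)^{-d-1}\operatorname{vol}M\cdot LT^d$ holds whenever $L\log T\to\infty$ and $L=o(T)$. This answers the questions in [FT1, Remark 1.3], and allows windows that shrink to zero.
3. For the geodesic flow of a closed negatively curved manifold, (B) has the same main term and remainder as Bérard's law [Be] for the square roots of the Laplace eigenvalues $\Lambda_j$. So the zeros in the upper half-plane, ordered by height, satisfy $s_j=i\sqrt{\Lambda_j}+O(1/\log j)$.

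I do not address the region $\operatorname{Re}s\le-\chi_0$, or whether the exponent in (A) is optimal.

**Method and credits.** Near height $1/h$, we show that $Z$ has the same zeros as a regularized determinant of $1-U+O(h^\beta)$, where $U$ is a smooth quantized Poincaré map. The proof draws on the following ideas:

* the Grassmann extension [CV, FT1] and the tensor factorization of the linear model [F, FT1];
* dyadic cone weights [BT] and mollified traces [GLP];
* quantum Poincaré maps [Bo, SZ];
* the Littlewood–Selberg treatment of the argument of a zeta function.

Two cancellations improve the natural error $h^{\beta/2}$ to $h^\beta$: the identity in Lemma 4.2(ii), and a parity argument in Proposition 5.2(c). From [FT1] we use only the meromorphic continuation and the first property quoted above.

**Notation.** On $V=\mathbb R^{2d}\ni x=(q,p)$, put $\Omega(x,x')=p\cdot q'-q\cdot p'$ and $\theta_x=\frac12\Omega(x,\cdot)$. Thus $\theta=\frac12(p\,dq-q\,dp)$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$. Inner products are linear in the first argument. The measures $d\nu,d\zeta,d\xi$ on $V$ are Lebesgue measure divided by $(2\pi)^d$.

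## 2. Poincaré sections

Fix $\chi>0$ and a continuous metric on $E_u$ with $|Df^tv|\ge e^{\chi t}|v|$ for $t\ge0$. An *adapted frame* is an orthonormal basis of $E_u(m)$, completed to a symplectic basis by vectors of $E_s(m)$. Each adapted frame comes from a Darboux chart centred at $m$, in which $\alpha=dz+\theta$. We take these charts from a $C^\infty$-bounded family. Let $\Sigma_m(\delta)=\{z=0,\ |x|<\delta\}$. Fix $t_+>0$ such that $5t_+$ is smaller than every period.

**Lemma 2.1.** There is $t_->0$ such that, for all small $\delta$, some finite disjoint union $\Sigma=\bigsqcup_j\Sigma_{m_j}(\delta)$ has two properties. Every orbit segment of length $t_+$ meets some $\Sigma_{m_j}(\delta/2)$. Successive visits of an orbit to $\Sigma$ are at least $t_-$ apart.

*Proof.* Take finitely many compact transversals meeting every orbit segment of length $t_+/4$. Choose a maximal $c\delta$-separated subset $\{m_j'\}$ of their union. Put $m_j=f^{u_j}m_j'$ with $u_j\in[0,t_+/4]$. For small $c$, the first property holds for any choice of the $u_j$.

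For fixed $j$, the pairs $(k,t)$ with $|t|\le t_+$ and $\operatorname{dist}(f^tm_j',m_k')=O(\delta)$ are covered by at most $C$ intervals of length $O(\delta)$, with $C$ independent of $\delta$. Choose the $u_j$ successively. Separation from the earlier discs excludes a set of values of $u_j$ of measure at most $C(2t_-+O(\delta))$. This is less than $t_+/4$ for small $t_-$ and $\delta$. ∎

Let $\mathcal G=\{g=(x,t):x\in\Sigma,\ f^tx\in\Sigma\}$. Locally $\mathcal G$ is a *branch* $t=\tau(x)$, $f^tx=F(x)=(Q,P)$, and $d\tau=F^*\theta-\theta$. Write $B_g=DF(x)$. The function
$$S=\tau+\tfrac12(p\cdot q+P\cdot Q)$$
satisfies $dS=q\,dp+P\,dQ$. When $(Q,p)$ are coordinates on the branch, write the Hessian $S''$ as
$$dq=S_0\,dQ+S_2\,dp,\qquad dP=S_1\,dQ+S_0^T\,dp .$$
Projected to $\Sigma$ along the flow, the bundles are $E_u=\{p=Y_uq\}$ and $E_s=\{q=Y_sp\}$, with $Y_u,Y_s$ symmetric.

In adapted frames $B_g=\operatorname{diag}(D,D^{-T})$, which corresponds to $S_0=D^{-1}$ and $S_1=S_2=0$. The coordinate frames differ from adapted frames by $o(1)$ as $\delta\to0$. The blocks $S_i$ depend smoothly on $D^{-1}$ and on these changes of frame, including at $D^{-1}=0$.

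We may therefore fix $\delta$ so that $(Q,p)$ are coordinates for all $t\ge-5t_+$, and so that for some $\eta_0\le\frac12$ and $\vartheta<1$,
$$\|Y_u\|,\|Y_s\|,\|S_1\|,\|S_2\|<\eta_0,\qquad\|S_0\|+\eta_0<\vartheta\qquad(t>0),\tag{2.1}$$
$$\|S_0\|+\|S_1-Y_u(Fx)\|+\|S_2-Y_s(x)\|\le Ce^{-\chi t}\qquad(t>0),\tag{2.2}$$
$$\|S_1\|,\|S_2\|<\min(\tfrac12,\|S_0^{-1}\|^{-1})\qquad(|t|\le5t_+).\tag{2.3}$$
Extend $Y_u,Y_s$ from each disc to $V$ by the nearest-point retraction. They remain $\beta$-Hölder.

Consider a symbol $\phi\in C_c^\infty(\mathcal G)$ with very small support. Cutting off the Taylor remainder extends $S$ to $V$, quadratic outside a compact set and with almost constant Hessian. Then $F$ extends to a symplectomorphism of $V$ that is affine outside a compact set, and the strict inequalities above persist. We call such a $\phi$ *elementary*. Every symbol supported in $t\ge-5t_+$ is a finite sum of elementary ones.

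List the visits of an orbit to $\Sigma$ as $x_m$, at increasing times $t_m$, $m\in\mathbb Z$. A symbol defines a matrix $\phi_{mn}=\phi(x_m,t_n-t_m)$. Matrix product and adjoint make $C_c^\infty(\mathcal G)$ a $*$-algebra, and functions on $\Sigma$ act as diagonal matrices. The map $\phi\mapsto\phi_\lambda=e^{-\lambda t}\phi$ is an algebra automorphism, and $(\phi^*)_\lambda=(\phi_{-\bar\lambda})^*$.

Choose $\rho\in C_c^\infty(\Sigma;[0,1])$ equal to 1 on the half-size discs. Put $b=1-\rho^2$ and
$$a_{mn}=\rho_m\rho_n\prod_{m<k<n}b_k\quad(m<n),\qquad a_{mn}=0\quad(m\ge n).$$
This is a smooth compactly supported symbol, with $t_-\le t\le t_+$ on its support.

Mark each visit independently with probability $\rho^2$. Then $(a^n)_{ml}$ is $\rho_m\rho_l$ times the probability that exactly $n-1$ intermediate visits are marked. In particular $0\le a^n\le1$.

Now regard the visits of an $m$-fold periodic orbit $\gamma^m$ as a cycle. The sum of $a^n(x,m|\gamma|)$ over these visits is $n$ times the probability that the cycle has exactly $n$ marks. It has at least one mark, and each point of $\gamma\cap\Sigma$ occurs $m$ times. Hence, for large $\operatorname{Re}s$,
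$$Z(s)=\exp\Big(-\sum_{n\ge1}\frac{c_n(s)}n\Big),\qquad c_n(s)=\sum_{g=(x,t):\,f^tx=x}\frac{a^n(g)e^{-st}}{|\det(1-B_g)|^{1/2}}.\tag{2.4}$$

## 3. The quantized Poincaré map

Let $h=1/\omega=\varepsilon^2$ be small, and let $\mathcal F=\bigoplus_jL^2(\mathbb R^d)$, with one summand for each disc. For elementary $\phi$, define
$$U[\phi]v(y)=(2\pi h)^{-d}\iint e^{i(p\cdot y-S(Q,p))/h}\,\phi\,|\det S_0|^{1/2}\,v(Q)\,dQ\,dp .$$
This maps the summand of the terminal disc to that of the initial disc. Extend $U$ linearly, with $U[1]=1$.

Taking $h=1$, $\phi=1$ and the quadratic form with Hessian $S''(g)$ gives a unitary metaplectic operator $\mu_g$. Put $H(x)v(y)=e^{i(p\cdot y-p\cdot q/2)}v(y-q)$. Then
$$H(x)H(x')=e^{i\theta_x(x')}H(x+x'),\qquad\mu_gH(B_gx)=H(x)\mu_g.$$

Let $G_0=\pi^{-d/4}e^{-|y|^2/2}$ and $G_\nu=H(\nu)G_0$. The map $\mathcal T_0v(\nu)=\langle v,G_\nu\rangle$ is an isometry. Put
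$$I_S[u](\nu',\nu)=(2\pi)^{-d/2}\iint e^{-iS}u\;G_\nu(Q)\overline{\widehat G_{\nu'}(p)}\,dQ\,dp .$$
If the derivatives of $S$ of order at least 2 are bounded, integration by parts gives
$$|I_S[u]|\le C_n\|u\|_{C^n}\langle\Delta\rangle^{-n},\qquad\Delta=(\nu_p,\nu_q')-\nabla S(\nu_q,\nu_p').\tag{3.1}$$

Write $O_1(h^j)$ for an operator of norm $O(h^j)$ and trace norm $O(h^{j-d})$. The standard bounds for semiclassical Fourier integral operators [Zw] give $U[\phi]=O_1(1)$, and $\|U[\phi]\|\le\sup|\phi|+o(1)$ for elementary $\phi$.

**Lemma 3.1.** Suppose all symbols below, including products, are supported in $|t|\le5t_+$. Then:

1. $U[\phi]U[\phi']=U[\phi\phi'+ih\phi'']+O_1(h^2)$, where $\phi''$ is real if $\phi,\phi'$ are.
2. $U[\phi]^*=U[\phi^*]+O_1(h)$.
3. $\operatorname{tr}U[\phi]=(2\pi h)^{-d}\int_\Sigma\phi(x,0)\,dx+O(h^\infty)$.
4. $\partial_\omega U[\phi]=iU\big[(-t+\frac12p\cdot q-\frac12P\cdot Q)\phi+ih\phi''\big]$, where $\phi''$ is real if $\phi$ is.

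*Proof.* We may assume the symbols are elementary. For (1), apply stationary phase to $S(Q_1,p)+S'(Q,p_1)-p_1\cdot Q_1$ in $(Q_1,p_1)$, where $S'$ belongs to $\phi'$. For (2), apply it to $p'\cdot Q+p\cdot Q'-S(Q,p)$ in $(Q,p)$. The critical values are the generating functions of the composed and inverse branches.

By (2.3), the diagonal blocks of both Hessians can be scaled to zero without losing invertibility. So both signatures vanish. The stationary phase expansion is therefore in powers of $ih$, with real differential operators as coefficients.

The leading amplitude is $\phi\phi'$, respectively $\phi^*$, times a positive factor depending only on the Hessians. In the quadratic case stationary phase is exact and the operators are unitary. This identifies the factor as the $|\det S_0|^{1/2}$ of the resulting branch.

In (3), the critical points of the phase $p\cdot Q-S$ are fixed points of $F$. By the choice of $t_+$, they occur only at $t=0$, where $S=p\cdot Q$.

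For (4), differentiate and remove the factor $y$ by integrating by parts in $p$. An amplitude $u$ becomes $i\big((p\cdot\partial_pS-S)u+ih\,p\cdot\partial_pu\big)$. ∎

The argument for (1), with (2.1) in place of (2.3), also gives $\mu_g\mu_{g'}=\mu_{gg'}$ for all positive times. Here $gg'$ means $g$ followed by $g'$.

Put $U_\lambda=U[a_\lambda]$. All estimates below are uniform for $\lambda$ in compact sets.

**Proposition 3.2.** If $|\operatorname{Re}\lambda|\ge Ch$, then $\|(1-U_\lambda)^{-1}\|\le C/|\operatorname{Re}\lambda|$.

*Proof.* The expected time to the next mark,
$$\bar\tau_m=\sum_{n>m}(t_n-t_m)\rho_n^2\prod_{m<k<n}b_k,$$
is a smooth function on $\Sigma$ with values in $[t_-,t_+]$. It satisfies $\bar\tau_{m-1}=t_m-t_{m-1}+b_m\bar\tau_m$.

For a finitely supported sequence $v$ on an orbit, put
$$w_m=\sum_{n>m}e^{-\lambda(t_n-t_m)}\rho_nv_n\prod_{m<k<n}b_k,\qquad y=(1-a_\lambda)v=v-\rho w .$$
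Then $w_{m-1}=e^{-\lambda(t_m-t_{m-1})}(w_m+\rho_my_m)$, that is,
$$e^{\lambda\bar\tau_{m-1}}w_{m-1}=e^{\lambda b_m\bar\tau_m}(w_m+\rho_my_m).$$

Let $\lambda_1=\operatorname{Re}\lambda$ and $E=e^{2\lambda_1b\bar\tau}$. We have $e^{2\lambda_1\bar\tau}-E=\lambda_1\rho^2E'$, where $E'=2\bar\tau\int_0^1e^{2\lambda_1\bar\tau(b+u\rho^2)}du$ is bounded below by a positive constant. Write $E'=c+R^2$ with $c>0$ constant and $R$ smooth. Summing squared moduli over $m$ gives an identity of symbols, in which $X_\lambda=1-a_\lambda$:
$$\lambda_1\big(c\,a_\lambda^*a_\lambda+(Ra_\lambda)^*Ra_\lambda\big)=(Ea_\lambda)^*X_\lambda+X_\lambda^*Ea_\lambda+X_\lambda^*E\rho^2X_\lambda.\tag{3.2}$$

Quantize (3.2) using Lemma 3.1. For $v\in\mathcal F$ we obtain
$$|\lambda_1|\,\|U_\lambda v\|^2\le C\|v\|\,\|(1-U_\lambda)v\|+Ch\|v\|^2.$$
Since $v=U_\lambda v+(1-U_\lambda)v$, the same bound holds for $|\lambda_1|\|v\|^2$. Finally, $1-U_\lambda$ is Fredholm of index zero. ∎

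At $\lambda=0$, (3.2) reads $X+X^*=X^*(1+b)X$, where $X=1-a$. Define
$$\Theta=(1+b)X-1,\qquad\Theta'=(1+b)X^*-1.$$
These are real elements of $1+C_c^\infty(\mathcal G)$, and
$$\Theta'\Theta=1,\qquad X=X^*\Theta.\tag{3.3}$$
Let $\mathcal P_\lambda=U[\Theta_\lambda]$. For fixed $0<\sigma<\frac14$, let
$$\mathcal R_\pm=\{|\operatorname{Re}\lambda\mp\sigma|\le\sigma/2,\ |\operatorname{Im}\lambda|\le\tfrac12\}.$$

**Proposition 3.3.** There are $\kappa>0$ and functions $E_\pm=O(h^{-d+\kappa})$, holomorphic in $\lambda$ and continuous in $(h,\lambda)$, such that
$$\det(1-U_\lambda)=e^{E_+}\ \text{ on }\mathcal R_+,\qquad\det(1-U_\lambda)=e^{E_-}\det\mathcal P_\lambda\ \text{ on }\mathcal R_-.\tag{3.4}$$
Moreover,
$$\partial_\lambda\log\det\mathcal P_\lambda=-(2\pi h)^{-d}\operatorname{vol}M+O(h^{1-d}),\tag{3.5}$$
$$\partial_\omega\arg\det\mathcal P_\lambda=-(2\pi h)^{-d}\operatorname{vol}M+O(h^{2-d})\qquad(\lambda\text{ real}).\tag{3.6}$$

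*Proof.* **The right side.** Expand $\operatorname{tr}U_\lambda^n$ into words in the elementary pieces of $a$, and dilate to $h=1$. The trace of a word is the integral of a cyclic product of matrix elements between states $G_{\nu_i}$, with $\nu_i=(q_i,p_i)$. By (3.1), the $i$-th factor decays rapidly in
$$\Delta_i=(p_{i+1},q_i)-\nabla S^{(i)}(q_{i+1},p_i).$$
By (2.1), the map $(\nu_i)\mapsto(\Delta_i)$ is a permutation of coordinates minus a $\vartheta$-contraction. It is therefore a diffeomorphism, with Jacobian at least $(1-\vartheta)^{2dn}$ in modulus. Hence
$$|\operatorname{tr}U_\lambda^n|\le(C\|a_\lambda\|_{C^{2d+1}})^n$$
uniformly in $h$.

For $|\operatorname{Im}\lambda|\le1$ and $\operatorname{Re}\lambda=\sigma_2$ large, this is at most $2^{-n}$. There $E_+=-\sum\operatorname{tr}U_\lambda^n/n$ is bounded by 1. By Proposition 3.2, $E_+$ continues to $\sigma/4\le\operatorname{Re}\lambda\le\sigma_2$ with derivative $O(h^{-d})$. The two-constants theorem gives $E_+=O(h^{-d+\kappa})$ on $\mathcal R_+$.

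**The left side.** By (3.3), $\mathcal P_\lambda$ has a bounded inverse, and
$$1-U_\lambda=(1-U_{-\bar\lambda})^*\,\mathcal P_\lambda\,(1+O_1(h))\quad\text{on }\mathcal R_-.$$
Taking determinants completes the proof of (3.4).

**The derivatives.** Let $w$ be a smooth function on $\mathcal G$ vanishing at $t=0$, and let $w\cdot\Theta_\lambda$ be the pointwise product. Matrix multiplication gives
$$\int_\Sigma\big(\Theta'_\lambda(w\cdot\Theta_\lambda)\big)(x,0)\,dx=\int_{\mathcal G}w\,a'\,dx,\qquad a'_{mn}=(1-b_m^2)(1-b_n^2)\prod_{m<k<n}b_k^2\quad(m<n).$$
The row and column sums of $a'$ both equal $1-b^2$. So the integral vanishes for $w=p\cdot q-P\cdot Q$. For almost every point of $M$, the sum of $a'_{mn}$ over the orbit segments $[t_m,t_n]$ containing it is 1. So the integral equals $\operatorname{vol}M$ for $w=t$.

By Lemma 3.1(1),
$$\mathcal P_\lambda^{-1}=(1-ihU[\phi''])\,U[\Theta_\lambda']+O(h^2),$$
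with $\phi''$ real for real $\lambda$. Insert this in $\operatorname{tr}(\mathcal P^{-1}\partial\mathcal P)$ and use Lemma 3.1. For $\partial_\lambda$ this gives (3.5). For $\partial_\omega$ and real $\lambda$ it gives
$$\partial_\omega\log\det\mathcal P_\lambda=i(2\pi h)^{-d}(-\operatorname{vol}M+ihc)+O(h^{2-d})$$
with $c$ real. Taking imaginary parts gives (3.6). ∎

## 4. The linear model

In this section all $g=(x,t)$ have $t>0$.

### 4.1. A smooth cocycle for the square root

Let $\mathcal D$ be the unit ball of complex $d\times d$ matrices in operator norm. The map $B_g$ sends the plane $\{p=Yq\}$ to $\{P=\Gamma(Y)Q\}$, and $q=n(Y)Q$ on it, where
$$n(Y)=(1-S_2Y)^{-1}S_0,\qquad\Gamma(Y)=S_1+S_0^TY\,n(Y).$$
By (2.1), $\Gamma(\mathcal D)\subset\vartheta\mathcal D$. The function
$$j(Y)=|\det S_0|^{-1/2}\det(1-S_2Y)^{1/2}$$
is holomorphic on $\mathcal D$ and equals $|\det n(Y)|^{-1/2}$ for real $Y$.

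Let $\mathcal B$ be the Bergman space of $\mathcal D$ with values in the exterior algebra $\bigwedge(\mathbb C^d\oplus\mathbb C^{d^2})$, graded by parity. Define
$$A_gu(Y)=j(Y)\,\textstyle\bigwedge\big(n(Y)\oplus\Gamma'(Y)^T\big)\,u(\Gamma(Y)).$$
Then $A_{gg'}=A_gA_{g'}$ and $\|A_g\|\le Ce^{Ct}$. Since $A_g$ factors through restriction to a smaller ball, it is trace class and is smooth in $g$ in trace norm.

An operator $u\mapsto w\cdot u\circ\Gamma$ of this kind has trace $\operatorname{tr}w(Y_*)/\det(1-\Gamma'(Y_*))$, where $Y_*$ is the fixed point of $\Gamma$ [R]. For closed $g$ we have $Y_*=Y_u(x)$. With $D=B_g|_{E_u}$, the supertrace is therefore
$$\operatorname{str}A_g=|\det D|^{1/2}\det(1-D^{-1})=|\det(1-B_g)|^{1/2}.\tag{4.1}$$

Let $e_x(Y)=\det(1-Y_s(x)Y)^{1/2}$, placed in degree 0. Let $e_x^\vee u$ be the value at $Y_u(x)$ of the degree-0 part of $u$. By (2.2),
$$|\det S_0|^{1/2}A_g=e_x\,e_{Fx}^\vee+O(e^{-\chi t}).\tag{4.2}$$

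### 4.2. The weight

Let $V_+=\{|\zeta_q|\ge|\zeta_p|\}$ and $V_-=V\setminus V_+$. Put
$$[\zeta]=\max(1,|\zeta_q|,|\zeta_p|),\qquad m(\zeta)=\pm\lfloor\log_2[\zeta]\rfloor\ \text{ on }V_\pm,\qquad W=2^{rm},$$
where $r$ is large. Let $\mathcal K=L^2(V,W^2d\zeta;\mathcal B)$.

In kernels, $\zeta'$ is the output variable and $\zeta$ the input variable. The *weighted kernel* is the kernel multiplied by $W(\zeta')/W(\zeta)$. Put $\Xi=[\zeta][\zeta']$ and
$$\mathcal A_l=\{(\zeta',\zeta):m(\zeta')\le m(\zeta)-l\}\qquad(l\in\mathbb Z).$$
Summing over the diagonals $m(\zeta)-m(\zeta')=\text{const}$ gives, for any operator $X$,
$$\|\text{part of }X\text{ on }\mathcal A_l\|_{\text{weighted}}\le2^{1-rl}\|X\|_{\text{unweighted}}.\tag{4.3}$$

**Lemma 4.1.** Let $S''$ satisfy (2.1), let $2^l\|S_0\|\le\frac14$, and let $\Delta=(\zeta_p,\zeta_q')-S''(\zeta_q,\zeta_p')$. Off $\mathcal A_l$,
$$\zeta'\in V_+\Rightarrow[\zeta']\le C\langle\Delta\rangle,\qquad\zeta\in V_-\Rightarrow[\zeta]\le C\langle\Delta\rangle,$$
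with $C$ depending only on $\vartheta$. Consequently $W(\zeta')/W(\zeta)\le C_r\langle\Delta\rangle^{4r}\Xi^{-r}$ off $\mathcal A_l$.

*Proof.* Use the norm $|\zeta|=\max(|\zeta_q|,|\zeta_p|)$. Then
$$\zeta'\in V_+\Rightarrow|\Delta|\ge(1-\eta_0)|\zeta'|-\|S_0\||\zeta|,\qquad\zeta\in V_-\Rightarrow|\Delta|\ge(1-\eta_0)|\zeta|-\|S_0\||\zeta'|.$$
If both cases occur, add the inequalities. If $\zeta,\zeta'\in V_+$, being off $\mathcal A_l$ gives $[\zeta]\le2^l[\zeta']$, so the first inequality suffices. The case $\zeta,\zeta'\in V_-$ is symmetric. ∎

### 4.3. The leading line

Let $\mathbf M_g$ be the operator on $\mathcal K$ with kernel $\overline{\langle\mu_gG_\zeta,G_{\zeta'}\rangle}\,A_g$. It satisfies $\mathbf M_{gg'}=\mathbf M_g\mathbf M_{g'}$.

Define a distribution $\ell_x$ and a functional $\ell_x^\vee$ by
$$\widehat{\ell_x}(p)=e^{-iY_s(x)p\cdot p/2},\qquad\ell_x^\vee(v)=(2\pi)^{-d/2}\int e^{-iY_u(x)Q\cdot Q/2}v(Q)\,dQ.$$
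Put
$$\psi_x(\zeta)=\overline{\langle\ell_x,G_\zeta\rangle}\,e_x,\qquad\psi_x^\vee(\zeta)=\overline{\ell_x^\vee(G_\zeta)}\,e_x^\vee .$$
We regard $\psi_x^\vee$ as a functional on $\mathcal K$ by integrating in $\zeta$.

**Lemma 4.2.** For large $r$:

(i) $\psi_x$ and $\psi_x^\vee$ are even in $\zeta$. The functions $[\zeta]^{r-2}W\psi_x$ and $[\zeta]^{r-2}W^{-1}\psi_x^\vee$ are bounded and $\beta$-Hölder in $x$, uniformly in $\zeta$.

(ii) $\psi_x^\vee\psi_y=1$ for **all** $x$ and $y$.

(iii) $\|\mathbf M_g-\psi_x\psi_{Fx}^\vee\|\le C_re^{-\chi t/4}$.

(iv) $\mathbf M_g\psi_{Fx}=\psi_x$ and $\psi_x^\vee\mathbf M_g=\psi_{Fx}^\vee$.

*Proof.* (i) The function $\psi_x$ is a Gaussian decaying in $\zeta_q-Y_s\zeta_p$, hence rapidly decaying on $V_+$. On $V_-$ we have $W\asymp[\zeta]^{-r}$. A derivative in $Y_s$ costs a factor $[\zeta]^2$. The argument for $\psi_x^\vee$ is symmetric.

(ii) A Fresnel integral of signature zero gives
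$$\int\ell_x^\vee(G_\zeta)\langle\ell_y,G_\zeta\rangle\,d\zeta=\det(1-Y_s(y)Y_u(x))^{-1/2}.$$
To justify it, replace $Y_s$ by $Y_s-iu$, use the resolution of the identity by the $G_\zeta$, and let $u\downarrow0$. The factor $e_x^\vee e_y$ is the reciprocal of this number.

(iii) Choose an integer $l=l(t)$ with $2^l\asymp e^{\chi t}$ and $2^l\|S_0\|<\frac14$. The kernel of $\mathbf M_g$ is $\overline{I_S[1]}\,|\det S_0|^{1/2}A_g$, with $S$ quadratic. The kernel of $\psi_x\psi^\vee_{Fx}$ is $\overline{I_{S_\infty}[1]}\,e_xe^\vee_{Fx}$, where $S_\infty''=\operatorname{diag}(Y_u(Fx),Y_s(x))$.

On $\mathcal A_l$, the first kernel contributes $O(2^{-rl}e^{Ct})$ by (4.3). The second weighted kernel is $O(\Xi^{-r})$ everywhere. Since $\Xi\ge2^l$ on $\mathcal A_l$, it contributes $O(2^{-l})$.

Off $\mathcal A_l$, both weighted kernels are $O(\Xi^{-r})$, by (3.1) and Lemma 4.1. Their difference is also $O(e^{-\chi t}\Xi^{r+2})$, by (2.2) and (4.2). A weighted geometric mean bounds it by $C_re^{-\chi t/4}\Xi^{(1-r)/2}$, which is square integrable.

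(iv) Apply (ii) and (iii) to $\mathbf M_g\mathbf M_{g'}=\mathbf M_{gg'}$ and to $\mathbf M_{g'}\mathbf M_g=\mathbf M_{g'g}$, and let the time of $g'$ tend to infinity. ∎

## 5. The transfer operator

For a branch, put $F_h(\xi)=F(\varepsilon\xi)/\varepsilon$ and $\tau_h(\xi)=\tau(\varepsilon\xi)/h$. For elementary $\phi$ with $t>0$, define
$$\mathcal L[\phi]u(\xi)=(\phi A)(\varepsilon\xi)\,e^{-i\tau_h(\xi)}\,u(F_h\xi)$$
on $\bigoplus_jL^2(V;\mathcal B)$, and extend linearly. The map $\phi\mapsto\mathcal L[\phi]$ is exactly multiplicative.

We use the wave packets
$$\Phi_{\nu,\zeta}(\xi)=\langle G_\nu,H(\xi)G_\zeta\rangle=e^{i\theta_\nu(\zeta)}\exp\Big(i\Omega(\zeta,\xi)+i\theta_{\nu-\zeta}(\xi)-\tfrac14|\xi-\nu+\zeta|^2\Big).$$
Moyal's identity says that $v\otimes\bar v'\mapsto\langle v,H(\cdot)v'\rangle$ is unitary. Hence $\mathcal Tu(\nu,\zeta)=\langle u,\Phi_{\nu,\zeta}\rangle$ is an isometry, and
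$$\langle\Phi_{\nu,\zeta}\circ B_g,\Phi_{\nu',\zeta'}\rangle=\langle\mu_gG_\nu,G_{\nu'}\rangle\,\overline{\langle\mu_gG_\zeta,G_{\zeta'}\rangle}.\tag{5.1}$$
We study $\mathbf L[\phi]=\mathcal T\mathcal L[\phi]\mathcal T^*$ on $\mathbf H=\bigoplus_jL^2(V,d\nu;\mathcal K)$. We also conjugate $U[\phi]$ by the unitary dilation that replaces $h$ by 1, without changing its name.

### 5.1. Kernels

Fix an elementary $\phi$. For a scalar or operator valued function $u(x,v)$, let $\operatorname{Op}(u)$ have kernel
$$e^{-i\tau_h(\nu')-i\theta_y(\nu)}\,u(\varepsilon\nu',\nu-y),\qquad y=F_h\nu'.$$
Schur's test gives $\|\operatorname{Op}(u)\|\le C\sup\langle v\rangle^{2d+1}\|u\|$.

Put $\tilde F\xi=(F(x+\varepsilon\xi)-F(x))/\varepsilon$. Define $\tilde\tau$ by $d\tilde\tau=\tilde F^*\theta-\theta$ and $\tilde\tau(0)=0$, and let $\tilde S$ be the corresponding generating function. Translating by $\nu'$ and $y$ gives
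$$\mathbf L[\phi]=\operatorname{Op}(K(\varepsilon)),\qquad\mathcal T_0U[\phi]\mathcal T_0^*=\operatorname{Op}(k(\varepsilon)).$$
Here $K$ is an operator in $\zeta$, and
$$K(\varepsilon,x,v)(\zeta',\zeta)=\int(\phi A)(x+\varepsilon\xi)\,e^{-i\tilde\tau(\xi)}\,\Phi_{v,\zeta}(\tilde F\xi)\,\overline{\Phi_{0,\zeta'}(\xi)}\,d\xi,$$
$$k(\varepsilon,x,v)=I_{\tilde S}\big[(\phi|\det S_0|^{1/2})(w_0+\varepsilon\,\cdot)\big](0,v),\qquad w_0=(Q(x),p).$$

We treat $\varepsilon\in[-1,1]$ and $x\in V$ as independent smooth parameters. Both $K$ and $k$ are unchanged when $\varepsilon,v,\zeta,\zeta'$ all change sign. By (5.1),
$$K(0,x,v)=k(0,x,v)\,\mathbf M_g,\qquad k(0,x,v)=\phi(g)\langle\mu_gG_v,G_0\rangle,\qquad g=(x,\tau(x)).\tag{5.2}$$

Let $w(x,v)=(\langle x\rangle\langle v\rangle)^{-2d-2}$. Fix a small $c>0$, and call a pair $(\zeta',\zeta)$ *far* if
$$1+|\zeta-DF(x')\zeta'|\ge c([\zeta]+[\zeta'])\quad\text{for all }x'.$$

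**Lemma 5.1.** Let $\partial$ be a derivative of order at most 2 in $(\varepsilon,x)$. Then
$$|\partial k|\le Cw,\qquad\|\partial K(\zeta',\zeta)\|\le Cw\,\Xi^{r_1},$$
where $r_1$ depends only on $d$. For far pairs, $r_1$ may be replaced by any negative number.

*Proof.* For $k$, use (3.1), where now $|\Delta|\ge c'|v|$ for some $c'>0$. The derivative $\partial$ contributes only polynomial factors.

For $K$, put $X=\tilde F\xi-v+\zeta$ and $X'=\xi+\zeta'$. The integrand is $e^{i\Psi}$, where $\Psi=\Omega(\zeta,\tilde F\xi)-\Omega(\zeta',\xi)$, multiplied by the amplitude
$$\phi A\;e^{i\Psi_0-(|X|^2+|X'|^2)/4},\qquad d\Psi_0=\theta_{X'}(d\xi)-\theta_X(d\tilde F).$$
Each $\xi$-derivative of $\tilde F$ of positive order is uniformly bounded. So each $\xi$-derivative of the amplitude is $O(e^{-(|X|^2+|X'|^2)/5})$. Applying $\partial$ to the integrand multiplies these bounds by a polynomial of fixed degree in $\xi,v,\zeta$.

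On the support of the integrand, each of $\langle\xi\rangle,\langle v\rangle,\langle x\rangle$ is at most $C\,\Xi\langle X\rangle\langle X'\rangle$. This proves the general bound.

For far pairs, $1+|\nabla\Psi|\ge c'([\zeta]+[\zeta'])$, while the higher derivatives of $\Psi$ are $O([\zeta])$. Repeated integration by parts gives the last assertion. ∎

On a fixed branch, the quantity $|\Delta|$ in Lemma 4.1 is comparable to $|\zeta-DF\,\zeta'|$. Suppose $2^l\|S_0\|\le\frac14$ on the extended branch. Then a pair off $\mathcal A_l$ is either far or lies in $V_-\times V_+$. In both cases,
$$\text{the weighted kernel of }\partial K\text{ is }O(w\,\Xi^{r_1-r})\text{ off }\mathcal A_l.\tag{5.3}$$
The value $l=-2$ is always allowed. On $\mathcal A_{-2}$ the ratio of weights is bounded, and pairs that are not far have $[\zeta]\asymp[\zeta']$. With Lemma 4.2(i), this gives, for large $r$,
$$\|\partial K\,\psi_y\|_{\mathcal K}+\|\psi_y^\vee\,\partial K\|_{\mathcal K^*}\le Cw,\tag{5.4}$$
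and the same bound for the $\beta$-Hölder norms in $y$.

### 5.2. Comparison with $U_\lambda$

Let $\psi$ and $\psi^\vee$ denote multiplication by $\psi_{\varepsilon\nu}$ and $\psi^\vee_{\varepsilon\nu}$. Define
$$J=\psi\,\mathcal T_0:\mathcal F\to\mathbf H,\qquad J^\vee=\mathcal T_0^*\psi^\vee:\mathbf H\to\mathcal F.$$
These are uniformly bounded, and $J^\vee J=1$.

Put $\sigma_0=\min(1,\chi t_-/(8t_+))$. Take $\sigma_1>1$ beyond the abscissa of convergence of (2.4), and let
$$\mathcal Q=\{-\sigma_0\le\operatorname{Re}\lambda\le\sigma_1,\ |\operatorname{Im}\lambda|\le1\}.$$
Write $\mathbf L=\mathbf L[a_\lambda]$ and $U=U_\lambda$.

**Proposition 5.2.** There are $r$ and $n_0$ such that, uniformly for $\lambda\in\mathcal Q$ and small $h$:

(a) $\|\mathbf L\|\le C$ and $\|J^\vee\mathbf L\|_{HS}\le Ch^{-d/2}$;

(b) $\mathbf LJ=JU+O(\varepsilon^\beta)$ and $J^\vee\mathbf L=UJ^\vee+O(\varepsilon^\beta)$;

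(c) $J^\vee\mathbf LJ=U+O(\varepsilon^{1+\beta})$;

(d) $\|(1-JJ^\vee)\mathbf L^{n_0}\|\le\frac14$.

*Proof.* For (a)–(c), it suffices to treat one elementary piece.

(a) Use (4.3) on $\mathcal A_{-2}$, and (5.3) with Schur's test on its complement. By (5.4), the squared Hilbert–Schmidt norm of $\psi^\vee\mathbf L$ is at most $C\iint w(\varepsilon\nu',v)^2\,d\nu'dv=O(h^{-d})$.

(b) We have $\mathbf L\psi=\operatorname{Op}(K(\varepsilon,x,v)\psi_{Fx+\varepsilon v})$. By (5.2), (5.4) and Lemma 4.2(iv), this symbol equals
$$k(\varepsilon,x,v)\psi_x+O(\varepsilon^\beta\langle v\rangle w).$$
Compose with $\mathcal T_0$. The second formula is proved in the same way.

(c) Taylor's formula gives
$$\psi_x^\vee K(\varepsilon,x,v)\psi_{Fx+\varepsilon v}=k(0,x,v)\,\psi_{Fx}^\vee\psi_{Fx+\varepsilon v}+\varepsilon\,\psi_x^\vee\partial_\varepsilon K(0,x,v)\psi_{Fx}+O(\varepsilon^{1+\beta}\langle v\rangle w).$$
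By Lemma 4.2(ii), the first term is exactly $k(0,x,v)$. Therefore
$$J^\vee\mathbf LJ-U=\varepsilon\,\mathcal T_0^*\operatorname{Op}(u)\mathcal T_0+O(\varepsilon^{1+\beta}),\qquad u=\psi_x^\vee\partial_\varepsilon K(0)\psi_{Fx}-\partial_\varepsilon k(0).$$
The function $u$ is odd in $v$, by the sign symmetry of $K$ and $k$ and the evenness of $\psi_x,\psi_x^\vee$. Both $u$ and its $\beta$-Hölder norm in $x$ are $O(\langle v\rangle^{-2d-2})$.

From the definitions,
$$\operatorname{Op}(u)\mathcal T_0G_\nu(\xi)=e^{-i\tau_h(\xi)}\int u(\varepsilon\xi,\zeta)\,\Phi_{\nu,\zeta}(F_h\xi)\,d\zeta,\qquad\mathcal T_0G_{\nu'}=\Phi_{\nu',0}.$$
Hence $\mathcal T_0\mathcal T_0^*\operatorname{Op}(u)\mathcal T_0\mathcal T_0^*=\operatorname{Op}(u'(\varepsilon))$, where
$$u'(\varepsilon,x,v)=\iint u(x+\varepsilon\xi,\zeta)\,e^{-i\tilde\tau(\xi)}\,\Phi_{v,\zeta}(\tilde F\xi)\,\overline{\Phi_{0,0}(\xi)}\,d\xi\,d\zeta.$$
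The factor multiplying $u$, and its $\varepsilon$-derivative, are $O(\langle\zeta\rangle e^{-c|v-\zeta|^2-c|\xi|^2})$. Thus
$$u'(\varepsilon)-u'(0)=O(\varepsilon^\beta\langle v\rangle^{-2d-1}).$$
By (5.1),
$$u'(0,x,v)=\langle\mu_gG_v,G_0\rangle\int u(x,\zeta)\,\overline{\langle\mu_gG_\zeta,G_0\rangle}\,d\zeta=0,$$
because the integrand is odd. This proves (c).

(d) Fix $n$, and let $o(1)$ refer to $h\to0$. Split $a_\lambda^n$ into elementary pieces $\phi_i$ by a partition of unity subordinate to a cover $\{O_i\}$ of multiplicity at most $2d+1$ in $\mathcal G$. On their supports, $nt_-\le t\le nt_+$ and $|\phi_i|\le e^{\sigma_0nt_+}$.

An orbit makes $O(n)$ visits in time $nt_+$. So the sets of initial points of the $O_i$ overlap $O(n)$ times, and so do the sets of terminal points. Up to $o(1)$, the operator $\operatorname{Op}(k_i(0))$ is localized to these two sets and has norm at most $\sup|\phi_i|$. For operator-valued functions $N_i(x)$, it follows that
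$$\Big\|\sum_i\operatorname{Op}(k_i(0)N_i)\Big\|\le Cn\,e^{\sigma_0nt_+}\max_i\sup_{\operatorname{supp}\phi_i}\|N_i\|+o(1).\tag{5.5}$$

Let $\mathbf L^0=\sum_i\operatorname{Op}(K_i(0))$, and take $l=l(nt_-)$ as in Lemma 4.2. By (5.3), the part of $\mathbf L^n-\mathbf L^0$ off $\mathcal A_l$ is $o(1)$. The unweighted norm of $\mathbf L^n$ is at most $C_1^n$, and by (5.5) so is that of $\mathbf L^0$, with $C_1$ independent of $r$. Thus (4.3) gives
$$\|\mathbf L^n-\mathbf L^0\|\le4C_1^n2^{-rl}+o(1).$$
Fix $r$ so large that the first term tends to 0 as $n\to\infty$.

Next apply (5.5) with $N_i=\mathbf M_g-\psi_x\psi^\vee_{Fx}$. By Lemma 4.2,
$$\|\mathbf L^0-JU[a_\lambda^n]J^\vee\|\le C_r\,n\,e^{-\chi nt_-/8}+o(1).$$
Since $(1-JJ^\vee)J=0$, a large $n=n_0$ gives (d). ∎

The bounds involve only finitely many derivatives of the symbols. Hence $\mathbf L$ is holomorphic in $\lambda$ in operator norm, and $J^\vee\mathbf L$ is holomorphic in Hilbert–Schmidt norm.

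## 6. An effective determinant

Put $\mathbf L_1=(1-JJ^\vee)\mathbf L$. By (b), $\mathbf L_1J=O(\varepsilon^\beta)$. Induction gives $\mathbf L_1^{n_0}=(1-JJ^\vee)\mathbf L^{n_0}+O(\varepsilon^\beta)$. So $\|\mathbf L_1^{n_0}\|\le\frac12$, and $(1-\mathbf L_1)^{-1}$ is uniformly bounded. Define
$$\widetilde U=J^\vee\mathbf L(1-\mathbf L_1)^{-1}J=J^\vee\mathbf LJ+\big[J^\vee\mathbf L(1-JJ^\vee)\big](1-\mathbf L_1)^{-1}\big[\mathbf L_1J\big].$$
Both brackets are $O(\varepsilon^\beta)$. Since $\beta\le1$, parts (a) and (c) give
$$\widetilde U=U+O(h^\beta),\qquad\|\widetilde U\|_{HS}=O(h^{-d/2}).\tag{6.1}$$

Let $\det_3$ be the third regularized determinant [S]. For trace class $X$, we have $\det_3(1-X)=\det(1-X)e^{\operatorname{tr}(X+X^2/2)}$. Set
$$D_h(\lambda)={\det}_3(1-\widetilde U)\,\exp\big(-\operatorname{tr}(U+U^2/2)\big).$$

This function is holomorphic in $\lambda$, and it is jointly continuous in $(h,\lambda)$. Indeed, Lemma 5.1 and dominated convergence show that $J^\vee\mathbf L$ is continuous in Hilbert–Schmidt norm, and that $1_{[\zeta']\le R}\mathbf L$ is norm continuous for each $R$. So $\mathbf L^*$ is strongly continuous. The same holds for $J^*$ and $(J^\vee)^*$, and hence for $(1-\mathbf L_1^*)^{-1}$. Thus $\widetilde U^*$ is continuous in Hilbert–Schmidt norm.

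**Proposition 6.1.** The quotient $Z(i/h+\lambda)/D_h(\lambda)$ is holomorphic and zero-free in the interior of $\mathcal Q$.

*Proof.* Fix $h$; constants may now depend on it. Write $c_n=c_n(i/h+\lambda)$.

**Step 1: mollified traces.** Let $\Pi_R$ be multiplication by $\varpi(\zeta/R)$, where $\varpi\in C_c^\infty(V)$ equals 1 near 0. The kernel of $\mathbf L\Pi_R$ is a Schwartz function with trace class values, and its seminorms grow polynomially in $R$. So $\|\mathbf L\Pi_R\|_{\rm tr}\le CR^C$. We claim that for every $j$,
$$\operatorname{str}(\mathbf L^n\Pi_R)=c_n+O(C_j\,n^jC^nR^{-j}),\tag{6.2}$$
with $C$ independent of $j$.

A Gaussian integration gives
$$\iint\varpi(\zeta/R)\,\Phi_{\nu,\zeta}(\xi+y)\overline{\Phi_{\nu,\zeta}(\xi)}\,d\nu\,d\zeta=e^{i\theta_\xi(y)-|y|^2/4}R^{2d}\check\varpi(Ry).$$
Here $\check\varpi$ is a Schwartz function with normalized integral 1 and vanishing higher moments.

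Expand $\mathbf L^n$ into at most $C^n$ words in elementary pieces. A word contributes an integral over $\xi_0$, with $\xi_{i+1}=F_h^{(i)}\xi_i$ and $y=\xi_n-\xi_0$. Given $y$, the points $\xi_i=(q_i,p_i)$ solve
$$(p_{i+1},q_i)=\nabla S^{(i)}(q_{i+1},p_i),\qquad q_n=q_0+y_q,\qquad p_0=p_n-y_p,$$
where the $S^{(i)}$ are the rescaled generating functions.

By (2.1), this is a fixed point problem for a $\vartheta$-contraction in the supremum norm. The derivatives of that contraction are bounded independently of $n$. So $\xi_0\mapsto y$ is a diffeomorphism, and each derivative of $\xi_i(y)$ of positive order is bounded independently of $i$ and $n$.

The word therefore contributes an integral of $R^{2d}\check\varpi(Ry)$ against a function of $C^j$ norm at most $C_jn^jC^n$. By (4.1), and since the Jacobian is $|\det(1-B_g)|^{-1}$, the values of these functions at $y=0$ sum to $c_n$. Taylor's formula proves (6.2).

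**Step 2: traces and eigenvalues.** The difference $\mathbf L-\mathbf L_1$ is compact. So the spectrum of $\mathbf L$ in $|z|>2^{-1/n_0}$ consists of isolated eigenvalues of finite multiplicity.

Near a given $\lambda$, choose $\varrho\in(2^{-1/n_0},1)$ so that the circle $|z|=\varrho$ avoids the spectrum. Let $\mathbf P$ be the finite-rank spectral projector for its exterior. On the odd summand of $\mathcal B$ we have $\mathbf L=\mathbf L_1$, so $\mathbf P$ vanishes there. For some $\varrho_-<\varrho<\varrho_+$, locally uniformly in $\lambda$,
$$\|\mathbf L^n(1-\mathbf P)\|\le C\varrho_-^n,$$
and the eigenvalues on the range of $\mathbf P$ have modulus greater than $\varrho_+$.

Let $b_n(R)=\operatorname{tr}(\mathbf L^n\mathbf P\Pi_R)$. Choose $\delta_1>0$ small, and then $j$ large in (6.2). We obtain
$$b_n(R)=c_n+O(\varrho^n)\qquad\text{for }e^{\delta_1n/2}\le R\le e^{2\delta_1n}.$$
Consequently $b_n(e^{\delta_1(m+1)})-b_n(e^{\delta_1m})$ is $O(\varrho^m)$ for $m\le n<m+\operatorname{rank}\mathbf P$.

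As a sequence in $n$, this difference satisfies the linear recurrence given by the characteristic polynomial of $\mathbf L$ on the range of $\mathbf P$. Running the recurrence backwards bounds it by $C\varrho^m\varrho_+^{n-m}$ for $n\le m$. Sum over $m\ge n$ and use $\Pi_R\to1$ strongly. This gives
$$c_n=\operatorname{tr}(\mathbf L^n\mathbf P)+O(\varrho^n).$$

**Step 3: determinants.** It follows that $\exp(-\sum z^nc_n/n)$ continues to $|z|<1/\varrho$ as $\det(1-z\mathbf L\mathbf P)$ times a zero-free holomorphic function of $(z,\lambda)$. These local continuations agree on overlaps. At $z=1$ they equal $Z(i/h+\lambda)$, by (2.4) and the identity theorem.

Let $X=JJ^\vee\mathbf L(1-\mathbf L_1)^{-1}$, which is Hilbert–Schmidt. Then
$$1-X=(1-\mathbf L)(1-\mathbf L_1)^{-1}=(1-\mathbf L\mathbf P)\,\big[(1-\mathbf L(1-\mathbf P))(1-\mathbf L_1)^{-1}\big].$$
The bracket is holomorphic and invertible, and it differs from 1 by a Hilbert–Schmidt operator. Regularized determinants are multiplicative up to an exponential factor, and $\det_3(1-X)=\det_3(1-\widetilde U)$. The proposition follows. ∎

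## 7. Proof of the theorem

### Part (A)

By Proposition 3.2 and (6.1), $1-\widetilde U$ is invertible when $\lambda\in\mathcal Q$ and $|\operatorname{Re}\lambda|\ge C_0h^\beta$. By Proposition 6.1, $Z(i/h+\lambda)$ does not vanish at such points of the interior of $\mathcal Q$.

Put $\sigma=\sigma_0/20$. By the theorem of Faure and Tsujii, all but finitely many $s\in\mathcal Z$ satisfy $|\operatorname{Re}s|<\sigma$. Taking $h=1/\operatorname{Im}s$, and using $Z(\bar s)=\overline{Z(s)}$, proves (A).

### Part (B)

We use the standard formulas [S]
$$|{\det}_3(1-X)|\le e^{C\|X\|\|X\|_{HS}^2},\qquad\partial\log{\det}_3(1-X)=-\operatorname{tr}\big(X^2(1-X)^{-1}\partial X\big).$$
The first gives $|D_h|\le e^{Ch^{-d}}$ on $\mathcal Q$. Integrating the second along the segment from $U$ to $\widetilde U$ gives
$$D_h=\det(1-U)\,e^{O(h^{\beta-d})}\quad\text{on }\mathcal R_\pm.$$
The exponent is holomorphic in $\lambda$ and continuous in $(h,\lambda)$. After decreasing $\kappa$, formula (3.4) therefore holds for $D_h$.

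Fix a large $T_0$, and suppose that neither $T_0$ nor $T$ is the ordinate of a zero. Consider the rectangle $|x|\le\sigma$, $T_0\le\omega\le T$. By Proposition 6.1 and Cauchy's formula in $\lambda$, the quotient $Z(x+i\omega)/D_{1/\omega}(x)$ is continuous and zero-free on it. So $2\pi(N(T)-N(T_0))$ is the change of $\arg D_{1/\omega}(x)$ around its boundary.

The bottom contributes $O(1)$. By (3.4), the right side contributes $O(T^{d-\kappa})$. By (3.4) and (3.6), the left side, traversed downwards, contributes
$$\frac{\operatorname{vol}M}{(d+1)(2\pi)^d}\,T^{d+1}+O(T^{d-\kappa}).$$

It remains to bound the top. Put $h=1/T$, $L=\log T$ and $g=h^dD_h'/D_h$. We must show that
$$\int_{-\sigma}^\sigma\operatorname{Im}g(x)\,dx=O(1/L).\tag{7.1}$$

We have $|D_h/D_h(\sigma)|\le e^{Ch^{-d}}$ on the disc $|\lambda-\sigma|\le12\sigma$. Landau's lemma [Ti, §3.9] gives
$$g(\lambda)=h^d\sum_j\frac1{\lambda-\lambda_j}+O(1)\qquad(|\lambda-\sigma|\le3\sigma),\tag{7.2}$$
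where the $\lambda_j$ are the zeros in $|\lambda-\sigma|\le6\sigma$. They satisfy $|\operatorname{Re}\lambda_j|\le C_0h^\beta$.

**Away from the axis.** By (7.2), $\operatorname{Re}g\ge-C_2$ on the rectangle $C_0h^\beta<\operatorname{Re}\lambda\le\sigma$, $|\operatorname{Im}\lambda|\le\sigma$. Hence $g/(g+2C_2)$ has modulus at most 1 there. On the right edge it is $O(h^\kappa)$, by (3.4) and Cauchy's estimate.

Seen from a real point $x\ge1/L$, that edge has harmonic measure at least $cx$. The two-constants theorem gives
$$|g(x)|\le Ce^{-cLx}\qquad(1/L\le x\le\sigma).\tag{7.3}$$
By (3.5), the same argument applies to $-g(-\lambda)-(2\pi)^{-d}\operatorname{vol}M$. So the range $|x|\ge1/L$ contributes $O(1/L)$ to (7.1).

**Near the axis.** Let $\gamma_j=\operatorname{Im}\lambda_j$. Since $|\operatorname{Re}\lambda_j|\le1/(2L)$,
$$\Big|\operatorname{Im}\int_{-1/L}^{1/L}\Big(\frac1{x-\lambda_j}-\frac1{1/L-\lambda_j}\Big)dx\Big|\le\frac C{1+L^2\gamma_j^2}\le\frac{C'}L\operatorname{Re}\frac1{1/L-\lambda_j}.$$
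Sum over $j$, and use (7.2) and (7.3) at $x=1/L$. The range $|x|\le1/L$ also contributes $O(1/L)$.

This proves (7.1), and hence (B) when $T$ is not an ordinate. Monotonicity of $N$ gives (B) for all $T$. ∎

## References

[Be] P. Bérard, *On the wave equation on a compact Riemannian manifold without conjugate points*, Math. Z. 155 (1977).

[Bo] E. Bogomolny, *Semiclassical quantization of multidimensional systems*, Nonlinearity 5 (1992).

[BT] V. Baladi, M. Tsujii, *Anisotropic Hölder and Sobolev spaces for hyperbolic diffeomorphisms*, Ann. Inst. Fourier 57 (2007).

[CG] M. Cekić, C. Guillarmou, *First band of Ruelle resonances for contact Anosov flows in dimension 3*, arXiv:2011.05959.

[CV] P. Cvitanović, G. Vattay, *Entire Fredholm determinants for evaluation of semiclassical and thermodynamical spectra*, Phys. Rev. Lett. 71 (1993).

[F] F. Faure, *Prequantum chaos: resonances of the prequantum cat map*, J. Mod. Dyn. 1 (2007).

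[FT1] F. Faure, M. Tsujii, *The semiclassical zeta function for geodesic flows on negatively curved manifolds*, Invent. Math. 208 (2017), 851–998; arXiv:1311.4932.

[FT2] F. Faure, M. Tsujii, *Fractal Weyl law for the Ruelle spectrum of Anosov flows*, arXiv:1706.09307.

[FT3] F. Faure, M. Tsujii, *Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum*, arXiv:2102.11196.

[GLP] P. Giulietti, C. Liverani, M. Pollicott, *Anosov flows and dynamical zeta functions*, Ann. of Math. 178 (2013).

[HK] S. Hurder, A. Katok, *Differentiability, rigidity and Godbillon–Vey classes for Anosov flows*, Publ. Math. IHÉS 72 (1990).

[R] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. 34 (1976).

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005, Chapter 9.

[SZ] J. Sjöstrand, M. Zworski, *Quantum monodromy and semi-classical trace formulae*, J. Math. Pures Appl. 81 (2002).

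[T] M. Tsujii, *On cohomological theory of dynamical zeta functions*, arXiv:1805.11992.

[Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.

[Zw] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
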